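\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1.}}

\title{An $\alpha$-potential game approach to Borel unfriendly partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An unfriendly partition of a graph is a pure Nash equilibrium of the game in which every vertex chooses one of two signs and wants to differ from its neighbors. This paper shows that a Borel graph of bounded degree need not have a Borel unfriendly partition. The counterexample is hyperfinite, and it has neither a Baire measurable unfriendly partition nor one that is measurable for a suitable quasi-invariant probability measure. The Radon--Nikodym derivatives of this measure along edges can be made arbitrarily close to one, whereas Conley and Tamuz proved existence for invariant measures. The proof constructs finite layered games with an $\alpha$-potential function of mean field type. The stationarity conditions of this function show that four mutually distant players never all choose the same sign in equilibrium. The same games yield an $\Omega(\log N)$ lower bound on the number of rounds needed by randomized or quantum distributed algorithms to find a locally optimal cut in $N$-vertex graphs of bounded degree, improving the earlier randomized bound $\Omega(\log\log N)$.
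\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

A partition of the vertices of a graph into two classes is unfriendly if every vertex has at least as many neighbors in the other class as in its own. Such partitions, also called locally optimal cuts, are the pure Nash equilibria of an anti-coordination game. On a finite graph this is a potential game in the sense of Monderer and Shapley \cite{MS}, and every maximum cut is an equilibrium. Compactness extends existence to all locally finite graphs; see \cite{AMP}.

Compactness does not produce a measurable strategy profile. A question attributed to Thomas (see \cite{CMU,CT}) asks whether every locally finite Borel graph has a Borel unfriendly partition. Conley and Tamuz \cite{CT} gave a positive answer for graphs of bounded degree and subexponential growth. They also obtained an unfriendly partition almost everywhere for graphs of finite average degree that preserve a probability measure. Conley, Marks and Unger \cite{CMU} obtained measurable and Baire measurable solutions for a class of acyclic graphs. We recall that a counterexample with unbounded degrees, based on rigidity and a parity obstruction, has been announced. We cannot supply a reference for it, and claim no priority for that case. To our knowledge, the question has remained open for graphs of bounded degree.

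A finite version of the question arises in distributed computing. On $N$-vertex graphs of bounded degree, finding a locally optimal cut requires $\Omega(\log N)$ communication rounds for deterministic algorithms and $\Omega(\log\log N)$ rounds for randomized ones \cite{BHLOS}. A polylogarithmic number of rounds suffices \cite{BBD}. These results leave an exponential gap in the randomized case.

In this paper, we answer the bounded degree question in the negative and raise the randomized lower bound to $\Omega(\log N)$. We state our mean field estimates in terms of an $\alpha$-potential function, a notion introduced in \cite{GLMSW} and developed by Guo, Li and Zhang \cite{GLZ}. This is a single function whose increments match those of each deviating player's cost within an error $\alpha$. Our setting resembles that of \cite{GLZ}, where $\alpha$ is governed by the asymmetry of the interaction, and mean field interactions lead to a small $\alpha$. In \cite{GLZ}, approximate equilibria are produced by minimizing the $\alpha$-potential function. Here the relation mainly runs in the opposite direction. Every exact equilibrium is almost stationary for an $\alpha$-potential function, so a sufficiently simple $\alpha$-potential function constrains all equilibria at once.

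\subsection{Outline of main results}\mbox{}

\head{Asymmetry and measurable equilibria}
A quasi-invariant measure $\mu$ gives different weights to the two ends of an edge. Suppose that the ratio of these weights is at most $\theta$. Symmetrizing the weights, as in the energy argument of \cite{CT}, gives a measurable profile in which almost every player has at most $\theta$ times as many neighbors of her own sign as of the other sign (Proposition \ref{prop:positive}). The main result, Theorem \ref{thm:borel}, shows that the error cannot be removed for any $\theta>1$. There is a bounded degree Borel graph with asymmetry at most $\theta$ that has no $\mu$-measurable, Baire measurable or Borel unfriendly partition.

\head{A layered game and its $\alpha$-potential function}
The counterexample is assembled from finite graphs $H_n$ whose degrees are bounded independently of $n$. Their players are arranged in layers of growing size, joined by expanders. Replacing the interaction along each expander by the product of two empirical means gives a function $\Phi$. It satisfies the $\alpha$-potential inequality for all but a fraction $\alpha$ of each layer (Proposition \ref{prop:alpha}).

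\head{Rigidity of equilibria}
Almost stationarity of $\Phi$ yields a two-step recursion for the empirical means. This recursion keeps them away from zero, with at most one exception (Proposition \ref{prop:profile}). Consequently, $H_n$ contains four players at mutual distance $\Omega(\log|H_n|)$ whose signs are not all equal in any equilibrium (Theorem \ref{thm:rigid}).

\head{Distributed computation of equilibria}
These four players cannot be distinguished locally. Hence every algorithm that uses at most $\frac1{100}\log_2N$ rounds succeeds with probability at most $e^{-\Omega(\sqrt N)}$ on some bounded degree graph (Theorem \ref{thm:local}). The bound allows shared randomness and quantum resources. Together with \cite{BBD}, it shows that the randomized complexity is $\log^{\Theta(1)}N$ for every sufficiently large degree bound.

\medskip
Several ingredients are classical. Graphs of exponential growth are used to transmit signals in majority dynamics \cite{GH}, and layered gadgets appear in the lower bound of \cite{BHLOS}. Giving half of a population a positive bias and half a negative one is the mechanism of the bimodal random field Ising model \cite{Aha}. The final measurability argument is a variant of the one for the graph $G_0$ in \cite{KST}.

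\section{Anti-coordination games on Borel graphs}\label{sec:framework}

\subsection{Equilibria and asymmetry}

All graphs are simple and undirected, and $[4]=\{1,2,3,4\}$. A \emph{profile} on a graph with vertex set $X$ is a map $\sigma:X\to\{-1,1\}$. Write
\[
S_\sigma(v)=\sum_{u\sim v}\sigma(u),
\]
and let $d^{=}_\sigma(v)$ and $d^{\ne}_\sigma(v)$ be the numbers of neighbors of $v$ with sign $\sigma(v)$ and $-\sigma(v)$, respectively.

\begin{definition}
A vertex $v$ is \emph{satisfied} if $\sigma(v)S_\sigma(v)\le0$. For $\theta\ge1$, it is \emph{$\theta$-satisfied} if $d^=_\sigma(v)\le\theta\, d^{\ne}_\sigma(v)$. A profile is an \emph{unfriendly partition} if every vertex is satisfied.
\end{definition}

A \emph{Borel graph} is a graph on a Polish space $X$ whose adjacency relation is Borel. It is \emph{hyperfinite} if its connectedness relation is an increasing union of Borel equivalence relations with finite classes.

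\begin{definition}
A Borel probability measure $\mu$ on $X$ is \emph{$\theta$-symmetric} if there is a Borel function $\rho$ from ordered pairs of adjacent vertices to $[\theta^{-1},\theta]$ such that $\rho(v,u)\rho(u,v)=1$ and, for every Borel $f\ge0$,
\begin{equation}\label{eq:transport}
\int\sum_{u\sim v}f(v,u)\dd\mu(v)=\int\sum_{u\sim v}f(u,v)\rho(v,u)\dd\mu(v).
\end{equation}
\end{definition}

The function $\rho$ is the Radon--Nikodym cocycle. On a finite graph, $\rho(v,u)=\mu(\{u\})/\mu(\{v\})$. The case $\theta=1$ is that of an invariant measure, and $\theta-1$ plays the role of the asymmetry of the interaction weights in \cite{GLZ}.

\begin{prop}\label{prop:positive}
Consider a Borel graph with degrees at most $\Delta$, where $\Delta\ge2$, and a $\theta$-symmetric measure $\mu$. There is a Borel profile under which $\mu$-almost every vertex is $\theta$-satisfied. If $\theta<(\Delta+1)/(\Delta-1)$, then $\mu$-almost every vertex is satisfied.
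\end{prop}

Proposition \ref{prop:positive} is essentially the argument of \cite{CT}, and is included for comparison with the next theorem. Its proof is in Section \ref{sec:props}.

\subsection{Nonexistence of measurable equilibria}

\begin{theorem}\label{thm:borel}
For every $\theta>1$, there exist a hyperfinite Borel graph $G$ of bounded degree and a $\theta$-symmetric probability measure $\mu$ such that
\begin{enumerate}
\item no $\mu$-measurable profile satisfies $\mu$-almost every vertex;
\item no Baire measurable profile satisfies a comeager set of vertices.
\end{enumerate}
In particular, $G$ has no Borel unfriendly partition.
\end{theorem}

The proof is given in Section \ref{sec:proof-borel}. The degree bound grows as $\theta\downarrow1$, and Proposition \ref{prop:positive} shows that it must.

\subsection{A lower bound for distributed algorithms}

In the LOCAL model \cite{Lin}, the vertices of an $N$-vertex graph know $N$ and carry distinct identifiers from $\{1,\dots,N\}$. They exchange messages with their neighbors for $T$ rounds, and then each outputs a sign. We use only the following consequence of the model.

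\begin{definition}
A \emph{$T$-local algorithm} assigns a random profile to each $N$-vertex graph with identifiers, subject to one condition. For every set $I$ of identifiers, the joint law of the outputs of the vertices in $I$ depends only on the subgraph, with identifiers, induced by the vertices within distance $T$ of $I$.
\end{definition}

This is the non-signaling property. It holds for $T$-round randomized algorithms, also with shared randomness, quantum messages and shared entanglement \cite{GKM}.

\begin{theorem}\label{thm:local}
There is a constant $\Delta$ such that the following holds for all sufficiently large $N$. For every $T$-local algorithm with $T\le\frac1{100}\log_2N$, there is an $N$-vertex graph with identifiers and with degrees at most $\Delta$ on which the algorithm outputs an unfriendly partition with probability at most $(34/35)^{\lfloor\sqrt N\rfloor-1}$.
\end{theorem}

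The proof is given in Section \ref{sec:proof-local}.

\section{Layered game and its $\alpha$-potential function}\label{sec:game}

Fix an integer $\ell\ge1$, which will control the asymmetry $\theta$, and set
\begin{equation}\label{eq:parameters}
\alpha=\frac1{1024\,\ell},\qquad q=2^{64}\alpha^{-3}=2^{94}\ell^3 .
\end{equation}

\subsection{Construction of the graphs}

Let $a,b\ge3$ be integers, and let $U,W$ be disjoint finite sets with $a|U|=b|W|$. An \emph{$(a,b)$-link} from $U$ to $W$ is a bipartite graph with degree $a$ on $U$ and degree $b$ on $W$, whose biadjacency matrix has second largest singular value at most $\sqrt a+\sqrt b$.

We use the following theorem of Brito, Dumitriu and Harris \cite{BDH}. For fixed $a,b\ge3$, a uniformly random simple bipartite graph with these degrees has second singular value at most $\sqrt{a-1}+\sqrt{b-1}+o(1)$, with probability tending to one as its size grows. Thus an $(a,b)$-link exists whenever $|U|$ is large enough in terms of $a$ and $b$.

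Only finitely many pairs $(a,b)$ occur below, and they depend only on $\ell$. Fix an even integer $M$ such that links exist for all these pairs whenever $|U|\ge M$.

\head{The chain $C_n$}
Let $n\ge1$ and $K=7n$. The graph $C_n$ has disjoint \emph{layers} $L_0,\dots,L_{K+\ell}$ with
\[
|L_0|=32q,\qquad |L_k|=32^kM\quad(1\le k\le K),\qquad |L_{K+i}|=32^KM\quad(1\le i\le\ell).
\]
Its edges and its remaining vertices are as follows.
\begin{enumerate}
\item Every vertex of $L_0$ is joined to all of $L_1$ and to one common additional vertex $z$.
\item For $1\le k<K$, there is a $(1024q,32q)$-link from $L_k$ to $L_{k+1}$.
\item Put $c_i=32(1+i/\ell)$ for $0\le i\le\ell$. For $1\le i\le\ell$, there is a $(c_iq,c_iq)$-link from $L_{K+i-1}$ to $L_{K+i}$.
\item For $1\le k<K$, the layer $L_k$ is divided into pairs. Each pair $\{u,u'\}$ receives its own \emph{anchor}: a new complete bipartite graph with sides $A$ and $A'$, each of size $16q$. The vertex $u$ is joined to all of $A$, and $u'$ to all of $A'$.
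\end{enumerate}
The last layer $L_{K+\ell}$ is called the \emph{port} of $C_n$.

\head{The graph $H_n$}
Let $H_1=C_1$. For $n\ge2$, take $C_n$ and four disjoint copies of $H_{n-1}$, with ports $P_1,\dots,P_4$. For each $i\in[4]$, add a $(32^{2+i}q,q)$-link from $P_i$ to the layer $L_{K-5+i}$ of $C_n$. The sizes are compatible because $|P_i|=32^{K-7}M$. The resulting graph is $H_n$, and its port is the port of $C_n$.

Mark one vertex $o$ in the layer $L_0$ of $C_1$. Its copies in $H_n$ are denoted by $o_w$, with $w=(w_2,\dots,w_n)\in[4]^{n-1}$. Here $o_{wi}$ is the vertex $o_w$ of the $i$-th copy of $H_{n-1}$.

\head{Basic properties}
All degrees in $H_n$ are at most
\[
\Delta=\max\{32M+1,\;2^{31}q\}.
\]
Every link used has $a,b\ge q$, so its second singular value is smaller than $\sqrt{ab}$ and it is connected. Hence $H_n$ is connected. There is a constant $C$, depending only on $\ell$ and $M$, such that
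\begin{equation}\label{eq:size}
|C_n|\le|H_n|\le C\,2^{35n},\qquad \operatorname{dist}(o_w,\text{port of }H_n)\ge n.
\end{equation}
The size bound follows from $|C_n|=O(32^{7n})$ and $|H_n|=|C_n|+4|H_{n-1}|$. The distance bound follows by induction, since a path can leave a copy of $H_{n-1}$ only through its port.

\subsection{The $\alpha$-potential function}

Consider the game on $H_n$ in which player $v$ minimizes the cost
\[
V_v(\sigma)=\frac{\sigma(v)S_\sigma(v)}{2q}.
\]
Let $\sigma^v$ be the profile obtained from $\sigma$ by changing the sign of $v$. Then $v$ is satisfied if and only if $V_v(\sigma^v)\ge V_v(\sigma)$.

For a layer $U$, let $m(U)=|U|^{-1}\sum_{u\in U}\sigma(u)$ be its empirical mean. If the layers $U$ and $W$ are joined by a link, let $a_{UW}$ be the number of neighbors in $W$ of a vertex of $U$. Let $E_0$ be the set of edges that belong to no link, that is, the edges in items (1) and (4) of all the chains in $H_n$. Define
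\begin{equation}\label{eq:Phi}
\Phi(\sigma)=\frac1{2q}\Bigg(\sum_{\text{links }\{U,W\}}a_{UW}|U|\,m(U)\,m(W)+\sum_{uv\in E_0}\sigma(u)\sigma(v)\Bigg).
\end{equation}
For a vertex $v$ in a layer $U$,
\begin{equation}\label{eq:field}
\Phi(\sigma^v)-\Phi(\sigma)=-\sigma(v)F(v),\qquad
F(v)=\frac1q\Bigg(\sum_{W\text{ linked to }U}a_{UW}\,m(W)+\sum_{u:\,uv\in E_0}\sigma(u)\Bigg).
\end{equation}

\begin{prop}\label{prop:alpha}
For every profile $\sigma$ on $H_n$ and every layer $U$, all but at most $\alpha|U|$ vertices $v\in U$ satisfy
\begin{equation}\label{eq:alpha}
\big|V_v(\sigma^v)-V_v(\sigma)-\big(\Phi(\sigma^v)-\Phi(\sigma)\big)\big|\le\alpha.
\end{equation}
Consequently, if every vertex of $U$ is satisfied, then $\sigma(v)F(v)\le\alpha$ for all but at most $\alpha|U|$ vertices $v\in U$.
\end{prop}

\begin{remark}
Inequality \eqref{eq:alpha} is the defining inequality of an $\alpha$-potential function in \cite{GLZ}. Here it may fail on a small set of players that depends on the profile. The game also has an exact potential, given by the cut size, but that potential depends on every edge of the expanders. The function $\Phi$ sees the links only through the empirical means.
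\end{remark}

\section{Rigidity of equilibria in the layered game}\label{sec:rigid}

Call a profile on $H_n$ an \emph{interior equilibrium} if every vertex outside the port of $H_n$ is satisfied. The negative of an interior equilibrium is an interior equilibrium. So is its restriction to each copy of $H_{n-1}$.

In this section, $L_0,\dots,L_{K+\ell}$ are the layers of the top chain $C_n$. Since neighbors prefer opposite signs, we work with
\[
x_k=(-1)^k\,m(L_k).
\]
A layer $U$ is \emph{polarized with sign $\kappa\in\{-1,1\}$} if $\kappa\, m(U)\ge1-2\alpha$.

\begin{prop}\label{prop:profile}
In every interior equilibrium of $H_n$, we have $x_0\in\{-1,1\}$. If $x_0=1$, then there is $j\in\{0,\dots,K\}$ such that
\[
x_k\ge1-2\alpha\quad\text{for }0\le k\le j,\qquad
-50\le1024\,x_k\le-12\quad\text{for }j+2\le k\le K.
\]
\end{prop}

\begin{remark}
The anchors give half of each layer a positive bias and half a negative bias. The mean of the layer therefore moves away from zero only if the adjacent layers push it with a force above a fixed threshold. Beyond the index $j+1$, the smaller adjacent layer cannot supply this force, so the larger one must. This keeps the mean of the larger layer away from zero as well. In this way the bounded set $L_0$ prevents arbitrarily large layers from being balanced.
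\end{remark}

The next proposition shows that a nonzero mean is transmitted down to the marked vertices.

\begin{prop}\label{prop:transmit}
There are signs $\varepsilon_w$, $w\in[4]^{n-1}$, such that the following holds for every interior equilibrium $\sigma$ of $H_n$ and every $\kappa\in\{-1,1\}$.
\begin{enumerate}
\item If $n\ge2$, $i\in[4]$ and $1024\,\kappa\,m(L_{K-5+i})\ge12$, then $P_i$ is polarized with sign $-\kappa$.
\item If the port of $H_n$ is polarized with sign $\kappa$, then $\sigma(o_w)=\varepsilon_w\kappa$ for all $w\in[4]^{n-1}$.
\end{enumerate}
\end{prop}

Together, these propositions give a constraint that holds in all equilibria.

\begin{theorem}\label{thm:rigid}
Let $n\ge2$, and let $\sigma$ be an interior equilibrium of $H_n$. For every $w\in[4]^{n-2}$, the four signs $\sigma(o_{w1}),\dots,\sigma(o_{w4})$ are not all equal.
\end{theorem}

Theorem \ref{thm:rigid} is proved in Section \ref{sec:proof-rigid}, and the propositions in Section \ref{sec:props}.

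\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm:rigid}}\label{sec:proof-rigid}

Replacing $\sigma$ by $-\sigma$ if necessary, assume that $x_0=1$. Let $j$ be given by Proposition \ref{prop:profile}. At least one of the pairs $\{K-4,K-3\}$ and $\{K-2,K-1\}$ does not contain $j+1$. Write this pair as $\{k,k+1\}$, where $k=K-5+i$ and $i\in\{1,3\}$.

Either both indices are at most $j$, or both are at least $j+2$. In each case, $x_k$ and $x_{k+1}$ have the same sign and absolute values at least $12/1024$. Hence $m(L_k)$ and $m(L_{k+1})$ have opposite signs. By Proposition \ref{prop:transmit}(1), the ports $P_i$ and $P_{i+1}$ are polarized with opposite signs. Applying Proposition \ref{prop:transmit}(2) to the corresponding copies of $H_{n-1}$ gives $\sigma(o_{wi})=-\sigma(o_{w(i+1)})$. \qed

\subsection{Proof of Theorem \ref{thm:borel}}\label{sec:proof-borel}

Choose $\ell$ with $2^{35/\ell}\le\theta$, and construct the graphs of Section \ref{sec:game}.

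\head{The graph}
For $n\ge1$, let $\Omega_n=[4]^{\{n+1,n+2,\dots\}}$, with the product topology and the uniform product measure $\nu_n$. For $n\ge2$, $i\in[4]$ and $\omega\in\Omega_n$, let $i\omega\in\Omega_{n-1}$ be the extension of $\omega$ whose $n$-th coordinate is $i$. Identify $C_n$ with its finite vertex set, and consider the Polish space
\[
X=\bigsqcup_{n\ge1}C_n\times\Omega_n.
\]
The graph $G$ on $X$ has the following edges, for all $n$ and all $\omega\in\Omega_n$:
\begin{itemize}
\item $(u,\omega)\sim(v,\omega)$, if $uv$ is an edge of $C_n$;
\item $(u,i\omega)\sim(v,\omega)$, if $n\ge2$, $u\in C_{n-1}$, $v\in C_n$, and the $i$-th copy of $u$ is adjacent to $v$ in $H_n$.
\end{itemize}
The edges are thus given by countably many homeomorphisms between clopen subsets of $X$. In particular, $G$ is Borel. Its degrees are at most $\Delta$.

For $\omega\in\Omega_n$, let $X_{n,\omega}$ be the set of all $(v,\omega')\in C_k\times\Omega_k$ such that $k\le n$ and $\omega'$ extends $\omega$. This finite set induces a copy of $H_n$, in which $o_w$ corresponds to $(o,w\omega)$. Only the vertices of its port have neighbors outside it. For fixed $n$, the sets $X_{n,\omega}$ and the remaining singletons are the classes of a Borel equivalence relation. These relations increase with $n$, and their union is the connectedness relation of $G$. Hence $G$ is hyperfinite.

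\head{The measure}
For $v\in C_n$, put
\[
\pi(v)=\begin{cases}2^{-35(n+i/\ell)}&\text{if }v\in L_{K+i}\text{ with }1\le i\le\ell,\\ 2^{-35n}&\text{otherwise.}\end{cases}
\]
On $\{v\}\times\Omega_n$, let $\mu$ equal $c\,4^{-n}\pi(v)\,\nu_n$. By \eqref{eq:size}, the total mass is finite, so $c>0$ can be chosen to make $\mu$ a probability measure.

Let $B\subset\Omega_n$ be Borel. For $u\in C_{n-1}$ we have
\[
\mu(\{u\}\times iB)=c\,4^{-(n-1)}\pi(u)\,\frac{\nu_n(B)}4=c\,4^{-n}\pi(u)\,\nu_n(B).
\]
Hence each of the maps $(v,\omega)\mapsto(u,\omega)$ and $(v,\omega)\mapsto(u,i\omega)$ that define the edges multiplies $\mu$ by $\pi(u)/\pi(v)$. Summing over these maps and their inverses gives \eqref{eq:transport} with $\rho((v,\cdot),(u,\cdot))=\pi(u)/\pi(v)$.

This ratio equals $2^{\pm35/\ell}$ on the links in item (3) of the construction. It equals $1$ on all other edges, because $\pi=2^{-35n}$ on the port of $C_{n-1}$. Thus $\mu$ is $\theta$-symmetric.

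\head{Nonexistence}
Let $\sigma$ be a profile on $X$, and define $f:\Omega_1\to\{-1,1\}$ by $f(\omega)=\sigma(o,\omega)$. For $n\ge2$, let $\Lambda_n(\omega)$ be the set of the four sequences that agree with $\omega$ outside the $n$-th coordinate. Call $\omega$ \emph{good} if every vertex in the component of $(o,\omega)$ is satisfied. By Theorem \ref{thm:rigid},
\begin{equation}\label{eq:lines}
f\text{ is not constant on }\Lambda_n(\omega),\qquad\text{for every good }\omega\text{ and every }n\ge2.
\end{equation}
The maps that define the edges, and their inverses, preserve null sets and meager sets. Therefore, if the unsatisfied vertices form a null set, then almost every $\omega$ is good. If they form a meager set, then comeager many $\omega$ are good.

Suppose that $\sigma$ is $\mu$-measurable and satisfies almost every vertex. Then $f$ is $\nu_1$-measurable. Hence there is $g:\Omega_1\to\{-1,1\}$, depending on finitely many coordinates, with $\nu_1(f\ne g)<1/4$. Choose $n$ beyond these coordinates, so that $g$ is constant on every $\Lambda_n(\omega)$. By \eqref{eq:lines}, for almost every $\omega$, at least one of the four points of $\Lambda_n(\omega)$ lies in $\{f\ne g\}$. Fubini's theorem gives $\nu_1(f\ne g)\ge1/4$, a contradiction. This proves (1).

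Suppose that $\sigma$ is Baire measurable and satisfies a comeager set of vertices. Then there are a cylinder $Z\subset\Omega_1$ and a set $Y$, comeager in $Z$, on which $f$ is constant. Choose $n$ beyond the coordinates that define $Z$. Permuting the values of the $n$-th coordinate is a homeomorphism of $Z$. Hence $\Lambda_n(\omega)\subset Y$ for comeager many $\omega\in Z$. One such $\omega$ is good, which contradicts \eqref{eq:lines}. This proves (2). \qed

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:proof-local}

Take $\ell=1$, and let $\Delta$ and $C$ be as in Section \ref{sec:game}. Put
\[
J=\lfloor\sqrt N\rfloor,\qquad n=\Big\lfloor\tfrac1{35}\log_2(\sqrt N/C)\Big\rfloor .
\]
For large $N$, we have $|H_n|\le\sqrt N$ and $T\le n-2$. Consider the graph formed by $J$ disjoint copies of $H_n$ and $N-J|H_n|$ isolated vertices. Assign the identifiers uniformly at random.

Fix $w\in[4]^{n-2}$. In each copy of $H_n$, call $\{o_{w1},\dots,o_{w4}\}$ a \emph{block}. By \eqref{eq:size}, the ball of radius $T$ around each of these $4J$ vertices lies in its own copy of $H_{n-1}$ and avoids the port of that copy. These balls are therefore disjoint, pairwise nonadjacent, and isomorphic as rooted graphs.

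Permuting the identifiers among the balls, along these isomorphisms, preserves the uniform distribution. It also leaves the union of the balls unchanged as a graph with identifiers. Since the algorithm is $T$-local, the $4J$ outputs are exchangeable random variables.

Among any eight signs, at least two of the $70$ subsets of size four are constant, because $\binom k4+\binom{8-k}4\ge2$ for $0\le k\le8$. Let $1\le t<J$. Conditionally on the outputs in the first $t-1$ blocks, the eight outputs in blocks $t$ and $t+1$ remain exchangeable. Thus block $t$ is constant with conditional probability at least $1/35$.

By Theorem \ref{thm:rigid}, no block is constant in an unfriendly partition. The success probability is therefore at most $(34/35)^{J-1}$. The same bound then holds for some fixed assignment of identifiers. \qed

\section{Proofs of Propositions \ref{prop:positive}, \ref{prop:alpha}, \ref{prop:profile} and \ref{prop:transmit}}\label{sec:props}

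\begin{proof}[Proof of Proposition \ref{prop:positive}]
For a Borel profile $\sigma$, define
\[
\Phi_\mu(\sigma)=\frac12\int\sum_{u\sim v}\sqrt{\rho(v,u)}\;\one_{\{\sigma(u)=\sigma(v)\}}\dd\mu(v)\in[0,\Delta\sqrt\theta].
\]
Let $I$ be a Borel independent set of vertices that are not $\theta$-satisfied. By \eqref{eq:transport}, changing the signs on $I$ changes $\Phi_\mu$ by
\[
-\int_I\sum_{u\sim v}\sqrt{\rho(v,u)}\,\sigma(u)\sigma(v)\dd\mu(v)
\le\theta^{-1/2}\int_I\big(\theta d^{\ne}_\sigma-d^=_\sigma\big)\dd\mu\le-c\,\mu(I).
\]
Here $c>0$ depends only on $\theta$ and $\Delta$, since the pair $(d^=_\sigma,d^{\ne}_\sigma)$ takes finitely many values.

A Borel graph with degrees at most $\Delta$ can be partitioned into $\Delta+1$ Borel independent sets \cite{KST}. Start from a constant profile and visit these sets cyclically. At step $t$, change the signs on the set $I_t$ of vertices of the visited set that are not $\theta$-satisfied. Then $\sum_t\mu(I_t)<\infty$.

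By the Borel--Cantelli lemma and \eqref{eq:transport}, for almost every $v$, the signs of $v$ and of all its neighbors are eventually constant. Every such $v$ is $\theta$-satisfied under the pointwise upper limit of the profiles, which is Borel.

Finally, a vertex that is not satisfied has $d^=_\sigma\ge d^{\ne}_\sigma+1$ and $d^{\ne}_\sigma\le(\Delta-1)/2$. It is therefore not $\theta$-satisfied when $\theta<(\Delta+1)/(\Delta-1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alpha}]
Let $W$ be linked to $U$, and write $a=a_{UW}$ and $b=a_{WU}$. For $v\in U$, put
\[
\xi_W(v)=\sum_{u\in W,\,u\sim v}\big(\sigma(u)-m(W)\big).
\]
The vector $(\sigma(u)-m(W))_{u\in W}$ has squared norm at most $|W|$. It is orthogonal to the constant vector, which is the top singular vector of the link. Since $|W|/|U|=a/b$ and $a,b\ge q$,
\[
\frac1{|U|}\sum_{v\in U}\xi_W(v)^2\le\big(\sqrt a+\sqrt b\big)^2\,\frac ab\le\frac{4a^2}q .
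\]

By \eqref{eq:field}, the left side of \eqref{eq:alpha} equals $|S_\sigma(v)/q-F(v)|=|\sum_W\xi_W(v)|/q$. Every layer satisfies $\sum_Wa_{UW}\le2^{31}q$. By Minkowski's inequality, the mean square of the left side of \eqref{eq:alpha} over $U$ is at most $2^{64}/q=\alpha^3$. Markov's inequality gives the first claim.

If $v$ is satisfied and \eqref{eq:alpha} holds, then $\Phi(\sigma^v)-\Phi(\sigma)\ge-\alpha$. By \eqref{eq:field}, this says that $\sigma(v)F(v)\le\alpha$.
\end{proof}

The following lemma expresses the almost stationarity of $\Phi$ in terms of the empirical means.

\begin{lemma}\label{lem:response}
Let $\sigma$ be an interior equilibrium of $H_n$. Then $\sigma$ is constant on $L_0$, and $x_0x_1\ge0$. Moreover, for $1\le k<K$, the number $h_k=1024\,x_{k+1}+32\,x_{k-1}$ satisfies
\begin{align}
h_k>18&\;\Longrightarrow\;x_k\ge1-2\alpha, & h_k<-18&\;\Longrightarrow\;x_k\le-1+2\alpha,\label{eq:outer}\\
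h_k>-14&\;\Longrightarrow\;x_k\ge-2\alpha, & h_k<14&\;\Longrightarrow\;x_k\le2\alpha.\label{eq:inner}
\end{align}
\end{lemma}

\begin{proof}
Satisfied vertices with the same neighborhood of odd size have the same sign, since their common value of $S_\sigma$ is nonzero. This applies to $L_0$, whose vertices have the neighborhood $L_1\cup\{z\}$. Thus $x_0=\pm1$, and
\[
x_0\big(-|L_1|\,x_1+\sigma(z)\big)\le-1.
\]
It follows that $x_0x_1\ge0$.

The same observation applies to each side of an anchor, because $16q+1$ is odd. A vertex of $A$ then has $16q$ neighbors of one sign in $A'$, and only one other neighbor. Hence $A$ and $A'$ have opposite signs. So the anchors contribute $16$ to $F(v)$ for exactly half of the vertices $v\in L_k$, and $-16$ for the other half.

For $v\in L_k$, put $\tau(v)=(-1)^k\sigma(v)$ and $\widetilde F(v)=-(-1)^kF(v)$. By \eqref{eq:field},
\[
\widetilde F(v)=h_k+\zeta_k+b(v).
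\]
Here $b(v)$ takes each of the values $\pm16$ on half of $L_k$. The term $\zeta_k\in[-1,1]$ comes from the link to a port $P_i$, and is zero if $L_k$ has no such link. For $k=1$, the term $32x_0$ in $h_1$ comes from the $32q$ neighbors in $L_0$.

By Proposition \ref{prop:alpha}, $\tau(v)\widetilde F(v)\ge-\alpha$ for all but at most $\alpha|L_k|$ vertices of $L_k$. Outside this exceptional set, $\widetilde F(v)>1$ forces $\tau(v)=1$.

If $h_k>18$, then $\widetilde F>1$ on all of $L_k$, so $x_k\ge1-2\alpha$. If $h_k>-14$, then $\widetilde F>1$ on half of $L_k$, so $x_k\ge-2\alpha$. The remaining two implications follow by considering $-\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
The first claim is part of Lemma \ref{lem:response}. Assume that $x_0=1$, and recall that $2\alpha\le2/1024$. Let $j\le K$ be the largest index such that $x_0,\dots,x_j\ge1-2\alpha$. There is nothing more to prove if $j\ge K-1$, so assume that $j\le K-2$.

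We first show that
\begin{equation}\label{eq:wall}
1024\,x_{j+1}\ge-32 .
\end{equation}
For $j=0$, this follows from $x_1\ge0$. For $j\ge1$, we have $x_j>2\alpha$, so \eqref{eq:inner} gives $h_j\ge14$. Hence $1024x_{j+1}\ge14-32$.

By \eqref{eq:wall} and the maximality of $j$, we have $|x_{j+1}|<1-2\alpha$. Then \eqref{eq:outer} gives $|h_{j+1}|\le18$. Since $31\le32x_j\le32$,
\begin{equation}\label{eq:start}
1024\,x_{j+2}=h_{j+1}-32\,x_j\in[-50,-13].
\end{equation}

We now prove by induction on $k\in\{j+2,\dots,K\}$ that
\begin{equation}\label{eq:induction}
-50\le1024\,x_k\le-12\qquad\text{and}\qquad1024\,x_{k-1}\ge-50 .
\end{equation}
The case $k=j+2$ follows from \eqref{eq:wall} and \eqref{eq:start}. Suppose that \eqref{eq:induction} holds for some $k<K$. Then $-1+2\alpha<x_k<-2\alpha$, so \eqref{eq:outer} and \eqref{eq:inner} give $-18\le h_k\le-14$. We also have $-2\le32x_{k-1}\le32$. Therefore
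\[
1024\,x_{k+1}=h_k-32\,x_{k-1}\in[-50,-12].
\]
This proves \eqref{eq:induction} for $k+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transmit}]
(1) All vertices of $P_i$ are satisfied. Each of them has $32^{2+i}q\ge32768q$ neighbors in $L_{K-5+i}$, has $c_\ell q=64q$ neighbors in the preceding layer of its own chain, and has no other neighbors. Hence, for $v\in P_i$,
\[
\kappa F(v)\ge32768\cdot\frac{12}{1024}-64=320>\alpha .
\]
By Proposition \ref{prop:alpha}, all but at most $\alpha|P_i|$ vertices of $P_i$ have sign $-\kappa$.

(2) We claim that $x_{K+\ell}\ge1-2\alpha$ implies $x_k\ge1-2\alpha$ for all $0\le k\le K+\ell$. The proof is by downward induction on $k$. Suppose that $x_{k+1}\ge1-2\alpha$.
\begin{itemize}
\item If $k=K+i$ with $0\le i<\ell$, then every $v\in L_k$ has
\[
-(-1)^kF(v)=c_{i+1}x_{k+1}+c_ix_{k-1}\ge c_{i+1}-c_i-128\alpha=\frac{32}\ell-128\alpha>\alpha,
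\]
by \eqref{eq:parameters}. Proposition \ref{prop:alpha} gives $x_k\ge1-2\alpha$.
\item If $1\le k<K$, then $h_k\ge1022-32>18$, and \eqref{eq:outer} applies.
\item If $k=0$, then $x_0x_1\ge0$ and $x_0=\pm1$ give $x_0=1$.
\end{itemize}
This proves the claim.

Now let the port be polarized with sign $\kappa$. Applying the claim to $\sigma$ or to $-\sigma$ shows that each $L_k$ is polarized with sign $(-1)^{K+\ell-k}\kappa$.

We conclude by induction on $n$. For $n=1$, the profile is constant on $L_0$, so $\sigma(o)=(-1)^{7+\ell}\kappa$. For $n\ge2$, part (1) shows that $P_i$ is polarized with sign $(-1)^{\ell+i}\kappa$. The induction hypothesis, applied to the $i$-th copy of $H_{n-1}$, gives $\sigma(o_{wi})=\varepsilon_{wi}\kappa$ with $\varepsilon_{wi}=(-1)^{\ell+i}\varepsilon_w$.
\end{proof}

\section{Conclusion}

Bounded degree does not guarantee a Borel unfriendly partition. An arbitrarily small asymmetry can destroy all measurable exact equilibria, although approximate ones persist. The degree bound in our construction is very large, and the graphs contain many cycles. The argument therefore does not decide the Borel question for small degrees or for acyclic graphs. It also leaves open whether $O(\log N)$ rounds suffice to find a locally optimal cut.

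\end{document}
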